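# Double affine Hecke algebras at roots of unity and crepant models of their centers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the double affine Hecke algebra of any root datum, with any Hecke parameters, at any root of unity. Every projective crepant partial resolution of the spectrum of its center carries a Cohen–Macaulay order which is Azumaya on the smooth locus, has the given algebra as its global sections, and has no higher cohomology. This order is derived equivalent to the algebra when the latter has finite global dimension. On a ℚ-factorial terminalization this condition is also necessary.

## Contents

Introduction
1. The double affine Hecke algebra
2. Roots of unity
3. Crepant models
4. Orders over the crepant models

A. Appendix
References
List of notations

## Introduction

When its modular parameter $q$ is a root of unity, a double affine Hecke algebra (DAHA) $\mathbf H$ is a finite module over its center. One would like to describe its representations by sheaves on a resolution of the spectrum $N$ of this center.

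For $GL_n$ this was done by Varagnolo and Vasserot [VV, 4.2.1, 4.2.7], on the model of [BFG]. They construct an Azumaya algebra on a deformed Hilbert scheme, show that its sections form the spherical DAHA and that its higher cohomology vanishes, and deduce derived equivalences. The order $l$ of $q$ must be a power of a large prime. Apart from the Azumaya property, their results also require some inequalities and the condition $t^l=1$ on the Hecke parameter $t$. Later, Ganev, Jordan and Safronov [GJS] proved the Azumaya property for all odd $l>1$ and all multiplicative quiver varieties. Wen [We] identified the quantum Hamiltonian reduction with the spherical DAHA of $GL_n$ for generic parameters. The case $q=1$ goes back to Oblomkov [O].

In this paper the root datum, the order $l$ and the Hecke parameters are arbitrary. By a *crepant model* we mean a normal variety $T$ with a projective, birational and crepant morphism to $N$. Our main result, Theorem 4.1.1, puts on every crepant model a sheaf of algebras $\mathfrak T$ such that

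- $\mathfrak T$ is maximal Cohen–Macaulay, and Azumaya over the smooth locus,
- $R\Gamma(T,\mathfrak T)=\mathbf H$,
- $R\Gamma$ is a derived equivalence if $\mathbf H$ has finite global dimension,
- the converse holds if $T$ is a ℚ-factorial terminalization.

Singular models cannot be avoided. Already for $t=1$ the variety $N$ has the singularity $(\mathfrak h\oplus\mathfrak h^*)/W$, which has no crepant resolution in types $D,E,F,G$ [GK]. For $GL_n$ and $t^l=1$ the Hilbert scheme is a crepant model, and we obtain the conclusions of [VV] for all $l$, see section 4.2.

The closest results in other types concern degenerations of the DAHA. Losev [L] constructs Procesi sheaves on terminalizations of symplectic quotient singularities, and Webster [W1] constructs tilting bundles on smooth resolved Coulomb branches. Both use reduction to large characteristic. Partial resolutions related to trigonometric Cherednik algebras appear in [BL] and [GKO]. We use neither Hamiltonian reduction nor positive characteristic.

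Section 1 introduces shift bimodules, which play the role of the $\mathbb Z$-algebra of [GS]. They are defined by divisibility conditions, in the spirit of [GKV], [T] and [K]. The straight line argument which gives their bases comes from Webster's extended category, see [W1].

Section 2 contains the main point. At a root of unity the shift bimodules form a graded algebra with a large center. We filter it by coweights, as in [BFN]. The associated graded module is a sum of base changes of conic modules [BG] over a toric ring. The Cohen–Macaulay property and the vanishing theorem then follow from toric geometry.

Section 3 shows that the varieties so obtained are exactly the crepant models. The tool is an estimate for discrepancies modelled on the age formula of [IR]. A related description of Coulomb branches by valuations is given in [W2].

Section 4 contains the main theorem. The derived equivalence adapts the argument of Bezrukavnikov and Kaledin [BK] to a singular variety. Three technical proofs are given in the appendix.

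## 1. The double affine Hecke algebra

### 1.1. Lattices and root systems

The ground field is $\mathbb C$. Let $Y$ be a lattice of rank $n$, let $X$ be its dual, and put $V=Y\otimes\mathbb R$. Let $W\subset GL(Y)$ be a finite group generated by reflections. Let $\Pi$ be the set of primitive $\alpha\in X$ whose kernel is the mirror of a reflection $s_\alpha\in W$. Then
$$s_\alpha\lambda=\lambda-\epsilon_\alpha\,\alpha(\lambda)\,\beta_\alpha,$$
with $\beta_\alpha\in Y$ primitive and $\epsilon_\alpha\in\{1,2\}$.

An affine root is a function $a=\alpha+k$ on $V$ with $\alpha\in\Pi$ and $k\in\epsilon_\alpha^{-1}\mathbb Z$. The reflections of $\widetilde W=Y\rtimes W$ are the corresponding elements $s_a$. Write $\tau_\lambda$ for the translation by $\lambda$. Fix an open alcove $C$ with $0\in\overline C$, and let $\Omega$ be its stabilizer. The alcove determines the simple affine roots and the Bruhat order. For $\xi\in V$ put $\|\xi\|=\sum_{\alpha\in\Pi}|\alpha(\xi)|$.

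**1.1.1. Lemma.** *If $\eta,\eta'\in C$ and $w'<w$, then $\|w'\eta-\eta'\|<\|w\eta-\eta'\|$.*

*Proof.* We may assume that $w'=s_aw$, where $a=\alpha+k$ has opposite signs on $C$ and $wC$. Put $\xi=w\eta-\eta'$. Then $a(w\eta)=c\,\alpha(\xi)$ with $0<c<1$, so $w'\eta-\eta'=(1-c)\xi+c\,s_\alpha\xi$. The function $\|\cdot\|$ is convex and $W$-invariant, and the term indexed by $\alpha$ makes the inequality strict. ∎

### 1.2. The algebra

Fix a root of unity $q$ of order $l\geqslant1$ and a square root of $q$. For $\mu\in X$ and $k\in\frac12\mathbb Z$ put $x^{\mu+k}=q^kx^\mu\in\mathbb C[X]$. The action of $\widetilde W$ on affine functions gives an action on the torus $H=\operatorname{Spec}\mathbb C[X]$. For $a=\alpha+k$ put $d_a=1-x^{\epsilon_\alpha a}$.

Let $F$ be the set of pairs $f=(a,i)$ with $a=\alpha+k$ an affine root and $1\leqslant i\leqslant\epsilon_\alpha$. We write $\alpha_f=\alpha$. The set $J=F/\widetilde W$ is finite, and we view functions on $J$ as functions on $F$. Put
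$$R=\mathbb C[\mathbf t_j^{\pm1};\,j\in J],\qquad P=R[X],\qquad \nu_f=1-\mathbf t_fx^a,\qquad \nu_a=\prod_i\nu_{(a,i)}.$$
The elements $\nu_f$ are prime and divide no $d_a$. Two of them are associate exactly when their indices have the same class in the finite set $F_l=F/lY$, and then they are equal. Since $\alpha$ is primitive, the class of $(a,i)$ is $\{(a+lk,i);\,k\in\mathbb Z\}$.

Let $K=\operatorname{Frac}P$ and $\mathbf D=K\rtimes\widetilde W$. We write elements of $\mathbf D$ as $\sum h_ww$. Put $\partial_a=d_a^{-1}(1-s_a)$. The nil-DAHA $\mathbf N\subset\mathbf D$ is generated by $P$, $\widetilde W$ and the $\partial_a$. By [KK] it has a left $P$-basis $(\partial_w)$, where $\partial_w$ is supported on $\{w'\leqslant w\}$ and its coefficient at $w$ is $\pm1/d_w$. Here $d_w$ is the product of the $d_a$ such that $a>0$ on $C$ and $a<0$ on $wC$.

Fix $t\in(\mathbb C^\times)^J$. A subscript $t$ denotes specialization at $\mathbf t=t$, and $\mathbf D_t=\mathbb C(X)\rtimes\widetilde W$. The DAHA is the subalgebra
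$$\mathbf H\subset\mathbf D_t$$
generated by $\mathbb C[X]$, $\Omega$ and the elements $\nu_a\partial_a$ with $a$ simple. This agrees with the definition by generators and relations, through Cherednik's embedding [C, 3.2.1].

**1.2.1. Examples.**

(a) Let $X$ be the character lattice of a reductive group with Weyl group $W$. If all $\epsilon_\alpha=1$, we get the DAHA of this root datum, with unequal parameters. If $\epsilon_\alpha=2$, then $2\alpha$ or $\alpha$ is a root of the group. In the first case specialize $\nu_a$ to $1-tx^{2a}$. In the second case specialize it to $(1-tx^a)(1+x^a)$ for $a\in\alpha+\mathbb Z$, and to $d_a$ otherwise. So all root data are covered.

(b) For $GL_n$ we get the algebra of [VV], with $q=\tau^{-2}$ and $t=\zeta^2$.

(c) For the hyperoctahedral group acting on $\mathbb Z^n$ we get the DAHA of type $C^\vee C_n$.

### 1.3. Shift bimodules

Let $\widetilde W$ act on $V\times\mathbb R^J$ through the first factor. For $p=(\eta,\kappa)$ and $f=(a,i)$ put $f(p)=a(\eta)+\kappa_f$. For $\psi\in\mathbb R^J$ put $p+\psi=(\eta,\kappa+\psi)$. Define
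$$\nu(p',p)=\prod_{f(p')>0\geqslant f(p)}\nu_f .$$
This is $\widetilde W$-equivariant. The element $\nu(p'',p)$ divides $\nu(p'',p')\nu(p',p)$, with equality if $p'$ lies on the segment $[p'',p]$. Put
$$B(p',p)=\Big\{\sum h_ww\in\mathbf N;\ \ h_w\in\nu(p',wp)\,P[d_a^{-1};\,\text{all }a]\Big\}.$$
Then $B(p'',p')B(p',p)\subset B(p'',p)$.

**1.3.1. Proposition.** *Let $p=(\eta,\kappa)$ and $p'=(\eta',\kappa')$ with $\eta\in C$ and $\eta'\in\overline C$. Then $B(p',p)$ has a left $P$-basis $(b_w)$ such that $b_w$ is supported on $\{w'\leqslant w\}$ and has coefficient $\nu(p',wp)/d_w$ at $w$.*

*Proof.* We construct $b_w$ for all $p'$ by induction on the length of $w$. For $w\in\Omega$ take $\nu(p',wp)w$. Otherwise $w\eta\notin\overline C$. Let $p''=(\eta'',\kappa'')$ be the last point of the segment from $p'$ to $wp$ with $\eta''\in\overline C$. There is a simple root $a$ with $a(\eta'')=0>a(w\eta)$. Then $s_aw<w$, and $\partial_a\in B(p'',p'')$ because $s_a$ fixes $p''$. With $b_{s_aw}\in B(p'',p)$ given by induction, put
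$$b_w=\pm\,\nu(p',p'')\,\partial_a\,b_{s_aw}.$$
Its coefficient at $w$ is $\nu(p',p'')\nu(p'',wp)/d_w=\nu(p',wp)/d_w$.

Now let $h\in B(p',p)$, and let $w$ be maximal in its support. Then $h_w\in d_w^{-1}P$ because $h\in\mathbf N$. As the $\nu_f$ are prime to the $d_a$, we get $h_w\in P\,\nu(p',wp)/d_w$. Subtract a multiple of $b_w$ and repeat. ∎

From now on let $p=(\eta,0)$ and $p'=(\eta',0)$ with $\eta,\eta'\in C$. For $\psi\in\mathbb Z^J$ put
$$B_\psi=B(p',p+l\psi).$$
This does not depend on $\eta,\eta'$. Since $q^l=1$, the element $\nu(\cdot,\cdot)$ is unchanged when $l\psi$ is added to both arguments. Hence $B_\psi B_{\psi'}\subset B_{\psi+\psi'}$.

The top coefficients of the $b_w$ do not vanish at $t$, so $B_{\psi,t}$ embeds in $\mathbf D_t$. The generators of $\mathbf H$ come from $B_0$, and their products along reduced words have the same top coefficients as the $b_w$, up to sign. Thus $B_{0,t}=\mathbf H$.

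### 1.4. Global dimension

For a face $\sigma$ of $\overline C$, let $\mathbf H_\sigma\subset\mathbf H$ be generated by $\mathbb C[X]$ and the $\nu_a\partial_a$ with $a$ simple and zero on $\sigma$. It is an affine Hecke algebra in the Bernstein presentation [Lu]. Call $t$ *regular* if the finite parahoric subalgebras of all the $\mathbf H_\sigma$ are semisimple. This is a Zariski open condition. It holds when all $\nu_a=d_a$, since these subalgebras are then group algebras. The following is proved in section A.1.

**1.4.1. Proposition.**

*(a) If $t$ is regular, then $\mathbf H$ has finite global dimension.*

*(b) Suppose that all $\epsilon_\alpha=1$ and that $t$ is constant. Then $\mathbf H$ has finite global dimension if and only if $\sum_{w\in W}t^{\ell(w)}\neq0$.*

## 2. Roots of unity

### 2.1. Localization over the torus

Write $y^\lambda=\tau_{l\lambda}$ and $K[Y]=\bigoplus_\lambda Ky^\lambda$. The group $\Gamma=\widetilde W/lY$ has order $l^n|W|$ and acts faithfully on $H$. So $\mathbf D$ is an Azumaya algebra of PI-degree $|\Gamma|$ over its center $\mathcal C=K[Y]^\Gamma$. Its reduced trace is
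$$\operatorname{tr}\Big(\sum h_ww\Big)=\sum_{\gamma\in\Gamma}\gamma\Big(\sum_\lambda h_{y^\lambda}\,y^\lambda\Big).$$
We write $h_\lambda$ for $h_{y^\lambda}$. Similarly $\mathbf D_t$ has center $\mathcal C_t=\mathbb C(X)[Y]^\Gamma$.

If $\tau_\lambda s_\alpha$ has a fixed point in $H$, then $q^{\mu(\lambda)}=1$ for all $\mu\in X$ vanishing on $\beta_\alpha$. So $\lambda\in\mathbb Z\beta_\alpha+lY$, and the class of $\tau_\lambda s_\alpha$ in $\Gamma$ is that of some $s_a$. The fixed locus of $s_a$ is $\{d_a=0\}$, and nontrivial translations in $\Gamma$ have no fixed point. Hence the inertia group of a prime divisor $D\subset H$ is $\{1,s_a\}$ if $d_a$ vanishes on $D$, and is trivial if no $d_a$ does.

Let $\mathfrak P$ be a prime of $P$ whose contraction to $\mathbb C[X]$ has height at most one. Let $I$ be its inertia group and $\mathcal O$ the strict henselization of $P_{\mathfrak P}$. For a $P^\Gamma$-module $M$ put $\hat M=M\otimes_{P^\Gamma}\mathcal O^I$. The ring $\hat P$ is a product of copies of $\mathcal O$ indexed by $\Gamma/I$. Let $1_{\mathfrak P}$ be the idempotent of the factor indexed by $I$. Then
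$$1_{\mathfrak P}\hat{\mathbf D}1_{\mathfrak P}=\operatorname{Frac}(\mathcal O)[Y]\rtimes I,\qquad \hat{\mathcal C}=\operatorname{Frac}(\mathcal O)[Y]^I .$$

When $I=\{1,s\}$ with $s=s_a$ and $a=\alpha+k$, put
$$\epsilon=\epsilon_\alpha,\quad \beta=\beta_\alpha,\quad y=y^{\beta},\quad z=\frac{1-x^{\epsilon a}}{1+x^{\epsilon a}},\quad \mathcal A=\mathcal O[Y]\Big[\frac{y-1}{z}\Big].$$
Then $s(z)=-z$ and $s(y)=y^{-1}$.

**2.1.1. Lemma.**

*(a) The algebra $\hat{\mathbf N}$ is a matrix algebra over its center.*

*(b) This center is $\mathcal O[Y]$ if $I=1$, and $\mathcal A^I$ otherwise.*

*Proof.* The idempotents of $\hat P$ are conjugate under $\widetilde W\subset\mathbf N$. So $\hat{\mathbf N}$ is a matrix algebra over $1_{\mathfrak P}\hat{\mathbf N}1_{\mathfrak P}$. If $I=1$, the $d_a$ are units and this corner is $\mathcal O[Y]$.

Otherwise the corner contains $\mathcal O\oplus\mathcal O\partial_a=\operatorname{End}_{\mathcal O^I}(\mathcal O)$, a $2\times2$ matrix algebra. So the corner is a matrix algebra over the centralizer of $\mathcal O$ and $s$, which lies in $\hat{\mathcal C}$. The center is computed in section A.2. ∎

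### 2.2. The center

Put $Z_\psi=B_\psi\cap\mathcal C$, and write $r_+=\max(r,0)$. Counting the factors in each class of $F_l$ gives
$$\nu(p,\,y^\lambda p+l\psi)=\prod_{f\in F_l}\nu_f^{\,(-\alpha_f(\lambda)-\psi_f)_+}.\tag{2.2.1}$$
Let $\mathbf r_{\lambda,\psi}$ be this element multiplied by $d_{y^\lambda}^{-1}y^\lambda$. The element $d_{y^\lambda}$ is given by a similar product. So $\gamma(\mathbf r_{\lambda,\psi})=\mathbf r_{\gamma\lambda,\psi}$ for $\gamma\in\Gamma$.

**2.2.2. Proposition.**

*(a) We have $\operatorname{tr}(B_\psi)\subset Z_\psi$. Hence $Z_\psi$ is a direct summand of $B_\psi$ over $P^\Gamma$, and $Z_{0,t}=Z(\mathbf H)$.*

*(b) If $h\in Z_\psi$ and $\|\lambda\|$ is maximal on its support, then $h_\lambda y^\lambda\in P\,\mathbf r_{\lambda,\psi}$.*

*(c) For each $\lambda$, some element of $Z_\psi$ equals $\sum_{\lambda'\in W\lambda}\mathbf r_{\lambda',\psi}$ up to terms of smaller norm.*

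*Proof.* (a) By 2.1.1(a) the trace preserves the localization of $\mathbf N$ at each height one prime of $P^\Gamma$. As $\mathbf N$ is free over $P$, it is the intersection of these localizations. The trace also preserves the divisibility conditions, because (2.2.1) is equivariant. The projector is $|\Gamma|^{-1}\operatorname{tr}$.

(b) Use 1.3.1, and 1.1.1 with $\eta=\eta'$.

(c) By the same two results, a multiple of $\operatorname{tr}(b_{y^\lambda})$ has this form. ∎

### 2.3. Toric degeneration

Fix $\chi\in\mathbb Z^J$. Consider the graded algebra $\mathsf B$ and its central subalgebra $\mathsf Z$, which is a domain:
$$\mathsf B=\bigoplus_{k\geqslant0}B_{k\chi},\qquad \mathsf Z=\bigoplus_{k\geqslant0}Z_{k\chi}.$$
Let $H^i_+$ denote local cohomology with respect to the ideal of elements of degree $k>0$.

**2.3.1. Theorem.** *The algebra $\mathsf Z$ is finitely generated, and $\mathsf B$ is a finitely generated maximal Cohen–Macaulay $\mathsf Z$-module. We have $H^i_+(\mathsf B)_k=0$ for all $i$ and all $k\geqslant0$.*

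*Proof.* **Step 1: the filtration.** Choose rational points $\eta,\eta'\in C$ such that all the vectors $\xi_w=w\eta-\eta'$ are regular. Filter $\mathsf B$ by giving $w$ the weight $\|\xi_w\|$. Filter $\mathsf Z$ by giving $y^\lambda$ the weight $\|l\lambda\|$. The weights are nonnegative and have a common denominator.

We have $\xi_{y^\lambda w}=\xi_w+l\lambda$. Further, $\|\xi+\xi'\|\leqslant\|\xi\|+\|\xi'\|$, with equality exactly when $\xi,\xi'$ lie in a common closed Weyl chamber. So $\mathsf B$ is a filtered $\mathsf Z$-module.

For a Weyl chamber $\mathfrak c$, consider the graded domain
$$\mathsf A_{\mathfrak c}=\bigoplus_{k\geqslant0}\ \bigoplus_{\lambda\in Y\cap\overline{\mathfrak c}}P\,\mathbf r_{\lambda,k\chi}.$$
It is a finitely generated algebra, as step 2 will show. By 2.2.2(b), keeping the top terms with $\lambda\in\overline{\mathfrak c}$ gives an injective ring homomorphism $\operatorname{gr}\mathsf Z\to\mathsf A_{\mathfrak c}$. Its image contains $P^\Gamma$ and all the $\mathbf r_{\lambda,k\chi}$, by 2.2.2(c). So $\mathsf A_{\mathfrak c}$ is finite over $\operatorname{gr}\mathsf Z$. By the Artin–Tate lemma $\operatorname{gr}\mathsf Z$ is finitely generated.

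By 1.1.1 and 1.3.1, the module $\operatorname{gr}\mathsf B$ is the finite direct sum of the modules
$$\mathsf M_{\mathfrak c,w}=\bigoplus_{k\geqslant0}\ \bigoplus_{\xi_w+l\lambda\in\mathfrak c}P\cdot\nu(p',\,y^\lambda wp+kl\chi)\,d_{y^\lambda w}^{-1}\,y^\lambda w,$$
where $w$ runs over representatives of $\Gamma$. The ring $\operatorname{gr}\mathsf Z$ acts on $\mathsf M_{\mathfrak c,w}$ through $\mathsf A_{\mathfrak c}$, by multiplication in $\mathbf D$.

**Step 2: conic modules.** Put $\Lambda=\mathbb Z^{F_l}\times Y\times\mathbb Z$. Let $\Sigma\subset\Lambda\otimes\mathbb R$ be the cone of the triples $(m,\lambda,k)$ such that
$$m_f\geqslant0,\qquad m_f+\alpha_f(\lambda)+k\chi_f\geqslant0,\qquad\lambda\in\overline{\mathfrak c},\qquad k\geqslant0 .$$
For $\theta\in\Lambda\otimes\mathbb Q$ put $M_\theta=\mathbb C[\Sigma\cap(\theta+\Lambda)]$. This is a module over the normal toric ring $M_0$. For fixed $(\lambda,k)$ the allowed $m$ form a translated orthant. So $M_\theta$ is free over the polynomial ring $Q=\mathbb C[\mathbb N^{F_l}]$. Map $Q$ to $P$ by sending the variable indexed by $f$ to $\nu_f$.

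Represent each class in $F_l$ by the element $f$ with $0<f(p')<l$. Take
$$\theta=\big((f(p')/l)_f,\ \xi_w/l,\ \delta\big),$$
with $\delta>0$ rational and small. We claim that
$$\mathsf A_{\mathfrak c}\simeq M_0\otimes_QP,\qquad \mathsf M_{\mathfrak c,w}\simeq M_\theta\otimes_QP .$$

The exponent of $\nu_f$ in $\nu(p',y^\lambda wp+kl\chi)$ is the number of integers $i\geqslant0$ with $i+f(wp)/l+\alpha_f(\lambda)+k\chi_f\leqslant0$. So an integer $m_f$ is at least this exponent exactly when
$$m_f\geqslant0,\qquad m_f+f(wp)/l+\alpha_f(\lambda)+k\chi_f>0 .$$
We have $f(wp)=f(p')+\alpha_f(\xi_w)$ and $f(wp)/l\notin\mathbb Z$. So, for small $\delta$, these are the first two conditions for $(m,\lambda,k)+\theta\in\Sigma$. The other two say that $\xi_w+l\lambda\in\mathfrak c$ and $k\geqslant0$.

Also $d_{y^\lambda w'}=d_{y^\lambda}d_{w'}$ when $\lambda\in\overline{\mathfrak c}$ and $\xi_{w'}\in\mathfrak c$. Thus sending $(m,\lambda,k)+\theta$ to $\prod_f\nu_f^{m_f}\,d_{y^\lambda w}^{-1}y^\lambda w$ gives the second isomorphism. The first one follows in the same way from (2.2.1).

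If $c\theta\in\Lambda$ for an integer $c>0$, then $M_\theta$ is a direct summand of $\mathbb C[\Sigma\cap c^{-1}\Lambda]$. This ring is finite over $M_0$, and is isomorphic to $M_0$ with degrees rescaled by $c$. Normal toric rings are Cohen–Macaulay [H], so $M_\theta$ is a finitely generated maximal Cohen–Macaulay module. Moreover the part of $H^i_+(M_\theta)$ of degree $k+\delta$ is a summand of $H^i_+(M_0)_{c(k+\delta)}$. For $k\geqslant0$ and $c$ large this is zero by Serre's theorem.

The module $M_\theta\otimes_QP$ is the quotient of $M_\theta\otimes_{\mathbb C}P$ by a regular sequence of degree zero. So it is Cohen–Macaulay, and its local cohomology vanishes in degrees $k\geqslant0$. It is torsion-free over $\mathsf A_{\mathfrak c}$, hence has full support. The theorem therefore holds for $\operatorname{gr}\mathsf B$ over $\operatorname{gr}\mathsf Z$.

**Step 3: lifting.** Finite generation passes from the graded objects to the filtered ones. Let $\mathcal B$ be the Rees module of $\mathsf B$, with Rees parameter $\hbar$.

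The locus where $\mathcal B$ is not Cohen–Macaulay is closed and does not meet $\{\hbar=0\}$. It is homogeneous for a nonnegative grading in which $\hbar$ has positive weight, so it is empty.

For $k\geqslant0$, the module $H^i_+(\mathcal B)_k$ is finitely generated over the Rees algebra of $Z_0$, and $\hbar$ acts on it surjectively. So it is zero by the graded Nakayama lemma. Now set $\hbar=1$. ∎

## 3. Crepant models

### 3.1. Discrepancies

Put $N=\operatorname{Spec}Z(\mathbf H)$ and $H^\vee=\operatorname{Spec}\mathbb C[Y]$. The function field of $N$ is $\mathbb L^\Gamma$, where $\mathbb L=\mathbb C(H\times H^\vee)$. Let $\mathrm{vol}$ be the translation invariant volume form of $H\times H^\vee$. It is $\Gamma$-invariant.

For a divisorial valuation $v$ of $\mathbb L^\Gamma$ with a center on $H/\Gamma$, put $\operatorname{ld}(v)=1+v(\mathrm{vol})$. Let $c(v)$ be the codimension of this center.

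Let $D\subset H$ be a prime divisor with uniformizer $z$. For $\mu\in X$ define a valuation of $\mathbb L$ by
$$v_\mu\Big(\sum h_\lambda y^\lambda\Big)=\min_\lambda\big(\operatorname{ord}_Dh_\lambda+\mu(\lambda)\big).$$
If $D$ has inertia group $\{1,s\}$, let $v_\pm$ be the order of vanishing along the prime ideal $(z,y\mp1)$. We consider $v_-$ only when $\epsilon=2$.

**3.1.1. Lemma.**

*(a) We have $\operatorname{ld}(v)\geqslant c(v)$.*

*(b) The valuations $v_\mu$ and $v_\pm$ restrict to multiples of valuations with $\operatorname{ld}=1$.*

*(c) Suppose that $\operatorname{ld}(v)=c(v)=1$, and extend $v$ to $\mathbb L$ with center $D$. Then either $v=v_\mu$ for some $\mu$, or $v$ has inertia group $\{1,s\}$. In the second case, if $v(y^\lambda)=0$ for all $\lambda\in\ker\alpha$, then $2v=v_\pm$.*

*Proof.* Extend $v$ to $\mathbb L$, with value group $e^{-1}\mathbb Z$. The inertia group is generated by an element $\gamma$ of order $e$. It multiplies a uniformizer by a primitive root of unity $\zeta$, to first order. If $\gamma(h)=\zeta^jh$, then $v(h)\in j/e+\mathbb Z$.

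A form $\bigwedge_{i=1}^{2n}d\log h_i$ has at most a simple pole along any divisor. It has a pole exactly when the initial forms of the $h_i$ are algebraically independent. So, by the Hurwitz formula,
$$\mathrm{vol}=\phi\bigwedge d\log h_i\quad\Longrightarrow\quad\operatorname{ld}(v)\geqslant v(\phi),$$
with equality exactly in that case.

The element $\gamma$ fixes the center of $v$ on $H$ pointwise. Let $\rho$ be the rank of $\gamma-1$ on $V$, and put $c=c(v)$. At the generic point of the center choose coordinates $z_1,\dots,z_n$ which are eigenfunctions of $\gamma$, such that $z_1,\dots,z_c$ generate the maximal ideal. Exactly $\rho$ of them are not invariant, and these are among the first $c$.

Put $Y'=Y\cap(\gamma-1)V$. Since $v$ is $\gamma$-invariant, $v(y^\lambda)=0$ for $\lambda\in Y'$. The center of $v$ on $\operatorname{Spec}\mathbb C[Y']$ is fixed pointwise by $\gamma$, so it is a closed point. Choose coordinates $u_1,\dots,u_\rho$ there which are eigenfunctions.

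Take for the $h_i$ the $z_i$, the $u_i$, and the $y^\lambda$ with $\lambda$ in a basis of $Y^\gamma$. Then $\phi$ is a unit times $z_1\cdots z_c\,u_1\cdots u_\rho$. The eigenvalues of $\gamma$ on $V$ are stable under inversion. So the $2\rho$ noninvariant factors contribute at least $\rho$ to $v(\phi)$, and the others at least $c-\rho$. This proves (a).

Suppose that $\operatorname{ld}(v)=c=1$. Then all these estimates are equalities, and $\rho\leqslant1$. If $\rho=0$, then $\gamma=1$ and $v(z)=1$. The initial forms of $z$ and of a basis of monomials $y^\lambda$ are algebraically independent over $\mathbb C(D)$, so $v=v_\mu$.

If $\rho=1$, then $\gamma=s$. We may take $u_1=(y\mp1)/(y\pm1)$, and $v(z)=v(u_1)=1/2$. If $v$ vanishes on the $y^\lambda$ with $\alpha(\lambda)=0$, independence of the initial forms gives $2v=v_\pm$. Since $s$ acts trivially on the residue field, $y^\epsilon$ has residue $1$. So the minus sign requires $\epsilon=2$. This proves (c).

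Conversely, $v_\mu$ has trivial inertia group, $v_\pm$ has inertia group $\{1,s\}$, and all the estimates are equalities for them. This proves (b). ∎

### 3.2. The varieties $T_\chi$

For $\chi\in\mathbb Z^J$ put $T_\chi=\operatorname{Proj}\mathsf Z_t$. Let $\mathfrak T_\chi$ be the sheaf of algebras on $T_\chi$ associated with $\mathsf B_t$. Note that $T_0=N$.

**3.2.1. Proposition.**

*(a) The variety $T_\chi$ is normal and Gorenstein, with canonical singularities. Its canonical sheaf is generated by $\mathrm{vol}$. In particular $T_\chi$ is a crepant model of $N$.*

*(b) The sheaf $\mathfrak T_\chi$ is maximal Cohen–Macaulay, and the trace form identifies it with its dual.*

*(c) We have $\mathfrak T_\chi(T_\chi)=\mathbf H$ and $H^i(T_\chi,\mathfrak T_\chi)=0$ for $i>0$.*

*Proof.* We first study $\mathcal T=\operatorname{Proj}\mathsf Z$ and the sheaf $\mathfrak B$ associated with $\mathsf B$. Both are Cohen–Macaulay, by 2.3.1 and 2.2.2(a). As $\mathsf B$ is free over $P$, each point of codimension one of $\mathcal T$ lies over a prime of $P^\Gamma$ of height at most one. Let $\mathfrak P\subset P$ lie over such a prime. Put $\omega=\mathrm{vol}\wedge\bigwedge_jd\log\mathbf t_j$. We check that, after base change to $\mathcal O^I$, the scheme $\mathcal T$ is regular, $\omega$ generates its canonical sheaf, and $\mathfrak B$ is a matrix algebra.

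Suppose that $\mathfrak P$ contains no $\nu_f$. Then $\hat B_\psi=\hat{\mathbf N}$ for all $\psi$, and 2.1.1 applies. The case $I=1$ is clear. Otherwise $\mathcal A=\mathcal O[Y][u]/(zu-y+1)$ is regular, and $\omega$ has a simple zero along $z=0$. The involution $s$ fixes this smooth divisor pointwise and acts freely elsewhere. So $\mathcal A^I$ is regular, and $\omega$ descends to a generator.

Suppose that $\mathfrak P=(\nu_f)$. Then $I=1$, the $d_a$ are units, and $\hat B_\psi$ is defined by the divisibility conditions alone. In particular
$$1_{\mathfrak P}\hat B_\psi1_{\mathfrak P}=\hat Z_\psi=\bigoplus_\lambda\nu_f^{(-\alpha_f(\lambda)-\psi_f)_+}\mathcal O\,y^\lambda .$$
Choose $\lambda$ with $\alpha_f(\lambda)=-\chi_f$. Then $\hat B_{k\chi}=y^{k\lambda}\hat B_0$, so we are reduced to degree zero. The ring $\hat Z_0=\mathcal O[\ker\alpha_f][u,u']/(uu'-\nu_f)$ is regular, and $\omega$ is a generator on it.

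Every element of $\Gamma$ has a lift $w$ such that $f(p)$ and $f(wp)$ lie between the same consecutive multiples of $l$. Then $1_{\mathfrak P}w$ and $w^{-1}1_{\mathfrak P}$ belong to $\hat B_0$. So all the primitive idempotents of $\hat P$ are equivalent in $\hat B_0$, which is thus a matrix algebra over $\hat Z_0$.

It follows that $\mathcal T$ is normal and that $\omega$ trivializes its canonical sheaf. So $\mathcal T$ is Gorenstein. The trace form $\mathfrak B\to\mathfrak B^\vee$ is a map of reflexive sheaves which is invertible in codimension one. So it is invertible.

The elements $\mathbf t_j-t_j$ form a regular sequence on $\mathsf B$ and on $\mathsf Z$. Duality for maximal Cohen–Macaulay sheaves commutes with such a reduction, which gives (b). The vanishing in 2.3.1 passes to $\mathsf B_t$, which gives (c). By adjunction $T_\chi$ is Gorenstein, with dualizing sheaf generated by $\mathrm{vol}$. It is integral because $Z_{k\chi,t}\subset\mathcal C_t$.

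Over the generic point of $H/\Gamma$, both $T_\chi$ and $N$ equal $\operatorname{Spec}\mathcal C_t$. This scheme is regular, and $\mathrm{vol}$ is a generator on it. Together with 3.1.1(a), this shows that $\operatorname{ld}(v)\geqslant1$ for every $v$ with a center on $N$.

So $\mathrm{vol}$ has no pole on the normalization of $T_\chi$. The canonical sheaf of the normalization is the conductor times $\mathrm{vol}$. Hence the conductor is trivial and $T_\chi$ is normal. The same inequality says that its singularities are canonical. ∎

### 3.3. Classification

Let $D\subset H$ be a prime divisor. Let $J_D\subset J$ be the set of orbits which contain some $f$ such that $\nu_{f,t}$ vanishes on $D$. The zero set of $\nu_{f,t}$ is irreducible. So $J$ is the disjoint union of the $J_D$, for $D$ modulo $\Gamma$.

Let $\mathcal V_D$ be the set of valuations with $\operatorname{ld}=1$ which have a center on $N$ and whose center on $H/\Gamma$ is the image of $D$. We rescale them so that $v(z)=1$.

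Apply section 2.1 to the prime $\mathfrak P$ generated by the ideal of $D$ and the $\mathbf t_j-t_j$. Then $\mathcal O_t$ is a discrete valuation ring, and $\hat Z_{\psi,t}\subset\operatorname{Frac}(\mathcal O_t)[Y]^I$ depends only on the restriction of $\psi$ to $J_D$. The following is proved in section A.3.

**3.3.1. Lemma.** *The set $\mathcal V_D$ has $|J_D|+1$ elements. There is a piecewise linear map*
$$\mathbb Q^{\mathcal V_D}\to\mathbb Q^{J_D}\times\mathbb Q,\qquad\delta\mapsto(\psi,o),$$
*such that, for all sufficiently divisible $k>0$ and all $h\in\mathcal C_t$,*
$$v(h)\geqslant k\delta_v\ \text{ for all }v\in\mathcal V_D\iff h\in z^{ko}\hat Z_{k\psi,t}.$$

**3.3.2. Theorem.** *Every crepant model $T$ is isomorphic over $N$ to some $T_\chi$. If $T$ is ℚ-factorial and terminal, then $\chi$ can be chosen outside any given finite union of hyperplanes.*

*Proof.* Every prime divisor of $T$ has $\operatorname{ld}=1$. By 3.1.1(a), it either belongs to some $\mathcal V_D$ or dominates $H/\Gamma$. The divisors of the second kind are those of the regular scheme $\operatorname{Spec}\mathcal C_t$.

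The rings $\mathcal C_t$ and $\mathbb C[X]^\Gamma$ are invariant rings of factorial rings, so their class groups are torsion. Hence $T$ has an ample Cartier divisor $E$ with no component of the second kind. Put $\delta_v=-v(E)$. Then
$$H^0(T,\mathcal O(kE))=\{h\in\mathcal C_t;\ v(h)\geqslant k\delta_v\text{ for all }D\text{ and all }v\in\mathcal V_D\}.$$

Apply 3.3.1 to one divisor $D$ in each $\Gamma$-orbit. The functions $\psi$ assemble into a function $\chi$ on $J$, and almost all the numbers $o=o_D$ are zero. After replacing $E$ by a multiple, we may assume that $\chi$ is integral, that 3.3.1 holds for all $k$, and that some $\varphi\in\mathbb C(X)^\Gamma$ has order $o_D$ along each $D$.

The module $Z_{k\chi,t}$ is a summand of a free $\mathbb C[X]$-module. So it is the intersection of its localizations at the height one primes of $\mathbb C[X]^\Gamma$. Therefore
$$H^0(T,\mathcal O(kE))=\varphi^kZ_{k\chi,t}$$
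for all $k$, and $T\simeq T_\chi$.

Now let $T$ be ℚ-factorial and terminal. Then each element of each $\mathcal V_D$ is a divisor of $T$. If $J_D=\emptyset$, the unique element of $\mathcal V_D$ is ℚ-principal. So the ample ℚ-divisors supported on the $\mathcal V_D$ with $J_D\neq\emptyset$ form a nonempty open cone.

On this cone the piecewise linear map $E\mapsto(\chi,(o_D))$ is injective, because an ample divisor is determined by the sections of its multiples. Its source and target have the same dimension by 3.3.1. So the functions $\chi$ which occur do not lie in a finite union of hyperplanes. ∎

Since $N$ has canonical singularities, ℚ-factorial terminal crepant models exist [BCHM, 1.4.3].

## 4. Orders over the crepant models

### 4.1. The main theorem

We say that a sheaf of algebras has finite global dimension if its sections over affine open sets do.

**4.1.1. Theorem.** *Let $q$ be a root of unity of any order $l$, and let $t$ be arbitrary. Every crepant model $T$ of $N=\operatorname{Spec}Z(\mathbf H)$ carries a coherent sheaf of $\mathcal O_T$-algebras $\mathfrak T$ with the following properties.*

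*(a) The sheaf $\mathfrak T$ is maximal Cohen–Macaulay. Over the smooth locus of $T$ it is an Azumaya algebra of PI-degree $l^n|W|$.*

*(b) We have $\mathfrak T(T)\simeq\mathbf H$ and $H^i(T,\mathfrak T)=0$ for all $i>0$.*

*(c) If $\mathbf H$ has finite global dimension, then so does $\mathfrak T$, and*
$$R\Gamma:D^b(\operatorname{Coh}(\mathfrak T))\to D^b(\operatorname{Mod}^{\mathrm{fg}}(\mathbf H))$$
*is an equivalence.*

*(d) If $T$ is ℚ-factorial and terminal, then $\mathfrak T$ has finite global dimension for every $t$. Its Azumaya locus is exactly the smooth locus of $T$. The functor $R\Gamma$ is an equivalence if and only if $\mathbf H$ has finite global dimension.*

*Proof.* By 3.3.2 we may take $T=T_\chi$ and $\mathfrak T=\mathfrak T_\chi$. Part (b) is 3.2.1(c).

(a) At a smooth point the maximal Cohen–Macaulay sheaf $\mathfrak T$ is free. By 3.2.1(b) its fiber has a nondegenerate trace form, so it is semisimple. Thus $\mathfrak T$ is separable there. Its center is $\mathcal O_T$, so it is Azumaya.

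(c) By 3.2.1(b), for every bounded complex $\mathcal F$ of coherent $\mathfrak T$-modules we have
$$R\mathcal Hom_{\mathfrak T}(\mathcal F,\mathfrak T)=R\mathcal Hom_{\mathcal O_T}(\mathcal F,\mathcal O_T).\tag{4.1.2}$$
In particular a module of finite projective dimension has projective dimension at most $2n$. So $\mathfrak T$ has finite global dimension if and only if, for any two simple modules, the groups $\operatorname{Ext}^i$ vanish for large $i$. The same holds for $\mathbf H$, which is the case $\chi=0$.

Since $\mathbf H$ has finite global dimension, $R\Gamma$ has the left adjoint $\operatorname{Loc}=\mathfrak T\otimes^L_{\mathbf H}(-)$ on bounded derived categories. By (b) this adjoint is fully faithful. For each $\mathcal F$ there is a triangle
$$\operatorname{Loc}R\Gamma(\mathcal F)\to\mathcal F\to\mathcal K,\qquad R\Gamma(\mathcal K)=0 .$$
Both $T$ and $N$ are Gorenstein with trivial canonical sheaf. So (4.1.2) and Grothendieck duality give
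$$R\operatorname{Hom}_{\mathfrak T}(\mathcal K,\mathfrak T)=R\operatorname{Hom}_{Z(\mathbf H)}(R\Gamma(\mathcal K),Z(\mathbf H))=0 .$$
Hence the triangle splits.

Take $\mathcal F=\mathfrak T\otimes\mathcal L^k$ with $\mathcal L$ ample and $k\in\mathbb Z$. Then $\mathcal K$ is a summand of a torsion-free sheaf. It vanishes on the open set where $T\to N$ is an isomorphism, so $\mathcal K=0$. Thus all the $\mathfrak T\otimes\mathcal L^k$ lie in the image of $\operatorname{Loc}$.

A complex killed by $R\Gamma$ is therefore right orthogonal to all of them, and so is zero. This proves the equivalence. Every coherent $\mathfrak T$-module is now a perfect complex, so $\mathfrak T$ has finite global dimension.

(d) By 3.3.2 and 4.1.3 below, we can choose $\chi$ such that $\mathfrak T$ has finite global dimension. At an Azumaya point the residue field then has finite projective dimension over $\mathcal O_T$, so the point is smooth. If $R\Gamma$ is an equivalence, the groups $\operatorname{Ext}^i$ between two simple $\mathbf H$-modules vanish for large $i$. So $\mathbf H$ has finite global dimension. ∎

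The proof of the next lemma uses only part (c). It combines Hayashi's derivations (see [VV, A.10.2]) with the local triviality of twistor deformations (compare [L]).

**4.1.3. Lemma.** *If $\chi$ avoids a certain finite union of hyperplanes, then $\mathfrak T_\chi$ has finite global dimension for every $t$.*

*Proof.* Let $0\neq\Delta\in R$ be the product of the discriminants of the finite parahoric algebras of section 1.4. Assume that $\chi$ takes distinct values on the exponents of $\Delta$. Let $\varpi$ be a formal variable and put $t'=te^{\varpi\chi}$. Then $\Delta(t')\neq0$. So $t'$ is a regular parameter over the algebraic closure $\Bbbk$ of $\mathbb C((\varpi))$.

Proposition 1.3.1 and its proof remain valid with $q$ replaced by an indeterminate $\mathbf q$, and the $b_w$ are compatible with specialization. Let $\varsigma$ be the automorphism $\mathbf t_j\mapsto\mathbf q^{-l\chi_j}\mathbf t_j$. It takes $B(p',p)$ to $B(p'+l\chi,p+l\chi)$. So
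$$\bigoplus_{k\geqslant0}B(p,p+kl\chi)\,\varsigma^k$$
is an algebra, and it is a flat deformation of $\mathsf B$.

Lift a nonzero element $\mathsf s\in\mathsf Z$ of degree $k>0$ to this algebra. The commutator with the lift, divided by $\mathbf q-q$, induces a derivation of $\mathsf B$ of degree $k$. This derivation takes $\mathbf t_j$ to $-klq^{-1}\chi_j\mathbf t_j\mathsf s$. So the degree zero part $A$ of $\mathsf B[\mathsf s^{-1}]$ has a derivation $\vartheta$ with $\vartheta(\mathbf t_j)=\chi_j\mathbf t_j$.

Compose $\exp(\varpi\vartheta)$ with specialization at $t$. We get a homomorphism
$$A'=A\otimes_R\mathbb C[[\varpi]]\to A_t[[\varpi]],$$
where $R$ maps to $\mathbb C[[\varpi]]$ by $\mathbf t\mapsto t'$. Both sides are free of $\varpi$-torsion, and the map is bijective modulo $\varpi$. So $A_t[[\varpi]]$ is the $\varpi$-adic completion of $A'$, and is flat over $A'$. For simple $A_t$-modules $M,M'$ it follows that
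$$\operatorname{Ext}^i_{A'}(M[[\varpi]],M'[[\varpi]])=\operatorname{Ext}^i_{A_t}(M,M')\otimes\mathbb C[[\varpi]].$$
The algebra $A'\otimes\Bbbk$ has finite global dimension by 1.4.1(a) and 4.1.1(c), applied over $\Bbbk\simeq\mathbb C$. So $\operatorname{Ext}^i_{A_t}(M,M')=0$ for large $i$. ∎

### 4.2. Azumaya algebras and Hilbert schemes

Let $\mathbf H_W\subset\mathbf H$ be the finite Hecke algebra of $W$.

**4.2.1. Corollary.** *Let $T$ be a smooth crepant model.*

*(a) Suppose that the symmetrizing idempotent $\mathbf e\in\mathbf H_W$ exists. Then $\mathbf e\mathfrak T\mathbf e$ is an Azumaya algebra of PI-degree $l^n$, and $R\Gamma(T,\mathbf e\mathfrak T\mathbf e)=\mathbf e\mathbf H\mathbf e$.*

*(b) Suppose that the stabilizer in $W$ of each point of $H$ is generated by reflections. Let $\hat N_x$ be the spectrum of the completed local ring at a closed point $x\in N$. Then $\mathfrak T$ splits on $\hat T_x=T\times_N\hat N_x$. If $\mathbf H$ has finite global dimension, its completion $\hat{\mathbf H}_x$ satisfies*
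$$D^b(\operatorname{Coh}(\hat T_x))\simeq D^b(\operatorname{Mod}^{\mathrm{fg}}(\hat{\mathbf H}_x)).$$

*Proof.* (a) This follows from 4.1.1, because $\mathbf e\mathbf D_t\mathbf e\simeq(\mathbb C(X)\rtimes Y)^W$ has PI-degree $l^n$.

(b) The scheme $\hat T_x$ is regular and integral, so it is enough to split $\mathfrak T$ at its generic point. Choose $x_0\in H$ with the same image as $x$ in $H/\Gamma$. Its stabilizer $\Gamma_0\subset\Gamma$ is isomorphic to the stabilizer of $x_0^l$ in $W$, which is a reflection group.

By section 2.1 the simple reflections of $\Gamma_0$ lift to reflections $s_a$. These have a common fixed point in $V$. So $\Gamma_0$ lifts to a subgroup of $\widetilde W$. After completion at the image of $x_0$, the algebra $\mathbf D_t$ is therefore Morita equivalent to $\operatorname{Frac}(\hat{\mathcal O}_{H,x_0})[Y]\rtimes\Gamma_0$. This is a matrix algebra over its center. Finally, the proof of 4.1.1(c) applies after base change to $\hat N_x$. ∎

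**4.2.2. Example.** By (2.2.1), the algebra $Z_0$ is stable under $\mathbf t_j\mapsto q\mathbf t_j$. So $Z(\mathbf H)$ does not change when $t_j$ is multiplied by $q$.

Take $GL_n$ and $t^l=1$. The center is then the same as for $t=1$, where $\mathbf H=\mathbb C[X]\rtimes\widetilde W$. So $N$ is the $n$-th symmetric power of $(\mathbb C^\times)^2$, and the Hilbert scheme is a smooth crepant model. Assume that $\sum_wt^{\ell(w)}\neq0$, as in [VV]. Then 1.4.1 and 4.2.1 give an Azumaya algebra with the properties stated in [VV, 4.2.1], and the equivalence of [VV, 4.2.7]. No restriction on $l$ and no further restriction on $t$ is needed.

**4.2.3. Remarks.**

(a) The sheaf $\mathfrak T$ is constructed from $\mathbf H$. We do not compare it with the sheaves obtained by Hamiltonian reduction in [VV] and [GJS]. For $GL_n$ and $t^l\neq1$, we do not identify $N$ with a multiplicative quiver variety.

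(b) We have used that $X$ and $Y$ are dual lattices. DAHAs attached to other pairs of lattices are not treated here.

## A. Appendix

### A.1. Proof of 1.4.1

(a) We use the resolution of Opdam and Solleveld [OS]. Write $\mathbf H=\mathbf H'\rtimes\Omega$, where $\mathbf H'$ is generated by the $\mathbf H_\sigma$. The group $\Omega$ is finitely generated and abelian, so it is enough to treat $\mathbf H'$ [MR, 7.5].

Let $M$ be an $\mathbf H'$-module. Consider the cellular complex of the polytope $\overline C/V^W$ with coefficient $\mathbf H'\otimes_{\mathbf H_\sigma}M$ on the face $\sigma$. The right $\mathbf H_\sigma$-module $\mathbf H'$ is free, with a basis indexed by minimal coset representatives $w$. Filter the complex by the length of $w$.

The graded piece indexed by $w$ is the chain complex, with coefficients in $M$, of the polytope relative to the union of the walls $a$ such that $ws_a<w$. For $w\neq1$ these walls have a common point, so the piece is acyclic. For $w=1$ its homology is $M$. So the complex resolves $M$.

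Thus $\mathbf H$ has finite global dimension if all the $\mathbf H_\sigma$ do. The same argument, in the Iwahori–Matsumoto presentation, reduces $\mathbf H_\sigma$ to its finite parahoric subalgebras.

(b) These subalgebras are Hecke algebras of reflection subgroups of $W$, whose Poincaré polynomials divide that of $W$. An equal parameter Hecke algebra is semisimple if its Poincaré polynomial does not vanish [GU]. This gives one implication.

Conversely, suppose that $\mathbf H$ has finite global dimension. It is free over $\mathbf H_W$, so the polynomial representation $\mathbb C[X]$ has finite projective dimension over $\mathbf H_W$. Over the affine Hecke algebra $\mathbb C[X]\,\mathbf H_W$ this representation is induced from the trivial $\mathbf H_W$-module. By the double coset decomposition, it has the trivial module as a summand. As $\mathbf H_W$ is self-injective, the trivial module is projective. So the Poincaré polynomial does not vanish at $t$. ∎

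### A.2. Proof of 2.1.1(b)

Let $I=\{1,s\}$. We have $\partial_a-\partial_{a+l/\epsilon}=d_a^{-1}(y^{-1}-1)s$. So $\mathcal A\subset1_{\mathfrak P}\hat{\mathbf N}1_{\mathfrak P}$, and $\mathcal A^I$ is contained in the center.

Fix $\lambda_1\in Y$ with $\alpha(\lambda_1)=1$. For $g\in\mathcal O$ put
$$U(g)=y^{s\lambda_1}\Big(\frac{y-1}{z}\Big)^{\epsilon-1}\frac{gy-s(g)}{z}.$$
This element is $s$-invariant. It lies in $\mathcal A$ because $g-s(g)\in z\mathcal O$. It is supported on the segment $[\lambda_1,s\lambda_1]$, and its coefficient at $\lambda_1$ is $gz^{-\epsilon}$.

Let $h$ be central, and let $\lambda$ have maximal norm in its support. By invariance we may assume that $r=\alpha(\lambda)\geqslant0$. By 1.1.1 we have $h_\lambda\in d_{y^\lambda}^{-1}\mathcal O=z^{-\epsilon r}\mathcal O$. If $r=0$, subtract $h_\lambda y^\lambda$. If $r>0$, subtract
$$y^{\lambda-r\lambda_1}\,U(z^{\epsilon r}h_\lambda)\,U(1)^{r-1}.$$
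This removes the terms $\lambda$ and $s\lambda$. It only changes other terms inside the segment $[\lambda,s\lambda]$, and these have smaller norm. By induction $h\in\mathcal A^I$. ∎

### A.3. Proof of 3.3.1

Let $F_D\subset F_l$ be the set of classes $f$ such that $\nu_{f,t}$ vanishes on $D$. Each such $\nu_{f,t}$ is a uniformizer, and $\alpha_f=\pm\alpha$ for a fixed $\alpha$. An orbit in $J_D$ contains at most one element of $F_D$ of each sign. If $I=1$ and $F_D=\emptyset$, then $\hat Z_{\psi,t}=\mathcal O_t[Y]$ and $\mathcal V_D=\{v_0\}$, so the lemma is clear. We exclude this case.

Write $v^j=v_{-j\alpha}$. The $y^\lambda$ with $\alpha(\lambda)=0$ are units of $\hat Z_{0,t}$. So, by 3.1.1, $\mathcal V_D$ consists of the restrictions of those $v^j$ and $v_\pm$ which are nonnegative on $\hat Z_{0,t}$. Two of these have the same restriction only if they are conjugate under the stabilizer of $D$.

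Let $M_\delta\subset\operatorname{Frac}(\mathcal O_t)[Y]^I$ be the set defined by the inequalities $v(h)\geqslant\delta_v$. We must compare it with $\hat Z_{\psi,t}$. The constructions below are piecewise linear in $\delta$, and we replace $\delta$ by a multiple whenever integrality is needed.

**Case 1: $I=1$.** By (2.2.1) we have
$$\hat Z_{\psi,t}=\bigoplus_\lambda z^{G_\psi(\alpha(\lambda))}\mathcal O_t\,y^\lambda,\qquad G_\psi(r)=\sum_{f\in F_D}(\mp r-\psi_f)_+\quad\text{for }\alpha_f=\pm\alpha .$$
Let $m_\pm$ be the number of $f\in F_D$ of each sign. The valuations which occur are the $v^j$ with $-m_+\leqslant j\leqslant m_-$. The module $M_\delta$ has the same form, with $G_\psi$ replaced by
$$G(r)=\max_j(\delta_j+jr).$$
This function is convex, with integral slopes going from $-m_+$ to $m_-$.

Suppose that the elements of $F_D$ lie in distinct orbits. Then no element of the stabilizer of $D$ changes the sign of $\alpha$, so the $v^j$ have distinct restrictions. The breakpoints of $G_\psi$ can be chosen freely. Hence $G=o+G_\psi$ for suitable $\psi$ and $o$.

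Otherwise some element of $\Gamma$ preserves $D$ and changes the sign of $\alpha$. Then $x^{2\alpha}$ is a power of $q$ on $D$. Since $I=1$, this forces $\epsilon_\alpha=1$. So $J_D$ is a single orbit and $m_+=m_-=1$. The valuations $v^{\pm1}$ are conjugate, so $\delta_1=\delta_{-1}$. Then $G=o+G_\psi$ with $o=\max(\delta_0,\delta_1)$ and $\psi=(\delta_0-\delta_1)_+$.

**Case 2: $I=\{1,s\}$.** Let $\nu_1,\dots,\nu_m$ be the $\nu_f$ with $f\in F_D$ and $\alpha_f=-\alpha$. They correspond bijectively to $J_D$, and the remaining $\nu_f$ are the $s(\nu_i)$. By 2.1.1(b), the module $\hat Z_\psi$ consists of the $h\in\mathcal A^I$ such that
$$h_\lambda\in\prod_i\nu_i^{(\alpha(\lambda)-\psi_i)_+}\,s(\nu_i)^{(-\alpha(\lambda)-\psi_i)_+}\ \mathcal O[z^{-1}].$$
This module and $M_\delta$ are graded by $Y/\mathbb Z\beta$. A nonzero homogeneous invariant element has two extreme terms $\lambda$ and $s\lambda$, with $r=\alpha(\lambda)\geqslant0$. It equals $y^{s\lambda}$ times a polynomial in $y$ of degree $\epsilon r$. We call $h_\lambda$ its top coefficient.

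*Step 1: generators.* Let $0\leqslant\psi_1\leqslant\dots\leqslant\psi_m$. Put $\Psi_i=\psi_1+\dots+\psi_i$, and for $r\geqslant0$ put
$$G_\psi(r)=\sum_i(r-\psi_i)_+-\epsilon r=\max_{0\leqslant i\leqslant m}\big((i-\epsilon)r-\Psi_i\big).$$
Put $g_k=\prod_{\psi_i<k}\nu_i$. Then $U(gg_k)$ lies in $\hat Z_{\psi^{(k)}}$ for each $g\in\mathcal O$, where $\psi^{(k)}_i$ is $1$ if $\psi_i\geqslant k$ and $0$ otherwise. Hence, for $r=\alpha(\lambda)>0$, the product
$$y^{\lambda-r\lambda_1}\,U(gg_1)\,U(g_2)\cdots U(g_r)\tag{A.3.1}$$
lies in $\hat Z_\psi$. Its top coefficient is $gz^{-\epsilon r}\prod_i\nu_i^{(r-\psi_i)_+}$.

Every top coefficient in $\hat Z_\psi$ has this form. So these products, together with $\mathcal O^I[\ker\alpha]$, span $\hat Z_\psi$. After specialization, all the coefficients of (A.3.1) have order at least $G_\psi(r)$. For $g=1$ the top coefficient has exactly this order.

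*Step 2: valuations.* Put $\omega_0=v_+$ and $\omega_i=v^{i-\epsilon}$ for $i\geqslant\epsilon$. If $\epsilon=2$, put also $\omega_1=v_-$. These valuations are pairwise nonconjugate. We claim that, on $\hat Z_{\psi,t}$,
$$\omega_0\geqslant0,\qquad\omega_i\geqslant-\Psi_i\ \ (\epsilon\leqslant i\leqslant m),\qquad\omega_1\geqslant-2\psi_1\ \ (\epsilon=2,\ m\geqslant1).\tag{A.3.2}$$
The first inequality holds on $\mathcal A$. The second follows from step 1. For the third, note that $v_-(U(g))\geqslant-2$ always, and that $v_-(U(g))\geqslant0$ if $z$ divides $g_t$. This divisibility holds for all factors of (A.3.1) with $k>\psi_1$.

For $\psi=0$, the valuations $\omega_i$ with $i>m$ are negative on $U(\nu_1\cdots\nu_m)$. So $\mathcal V_D=\{\omega_0,\dots,\omega_m\}$. Write $\delta_i$ for the bound attached to $\omega_i$.

*Step 3: comparison.* If $\epsilon=2$ and $m\geqslant1$, assume for now that $\delta_1\leqslant\delta_0$. Put $\ell_i(r)=\delta_i+(i-\epsilon)r$, except that $\ell_1(r)=(\delta_0+\delta_1)/2-r$ when $\epsilon=2$. Put $G=\max_{0\leqslant i\leqslant m}\ell_i$.

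Let $h\in M_\delta$ be homogeneous, and let $b$ be the least order of its coefficients. The reduction of $z^{-b}y^{-s\lambda}h$ modulo $z$ is a nonzero polynomial in $y$ of degree at most $\epsilon r$. It vanishes to order at least $\delta_0-b$ at $1$. If $\epsilon=2$ and $m\geqslant1$, it also vanishes to order at least $\delta_1-b$ at $-1$. So $b\geqslant\ell_i(r)$ for $i<\epsilon$. The other valuations bound $h_\lambda$ directly. Hence the top coefficient of $h$ has order at least $G(r)$.

On $r\geqslant0$ the function $G$ is convex, with integral slopes at least $-\epsilon$ and final slope $m-\epsilon$. So $G=o+G_\psi$ with $0\leqslant\psi_1\leqslant\dots\leqslant\psi_m$. We may assume that $o$ is even, and then, multiplying by $z^{-o}$, that $o=0$.

The function $G_\psi$ touches the line $(i-\epsilon)r-\Psi_i$. So $\ell_i\leqslant G_\psi$ gives $\ell_i(0)\leqslant-\Psi_i$. Thus $\delta_0\leqslant0$, and $\delta_i\leqslant-\Psi_i$ for $i\geqslant\epsilon$.

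Let $\epsilon=2$ and $m\geqslant1$. If $\psi_1>0$, then $G=\ell_0$ near $0$, so $\delta_0=0$ and $\delta_1\leqslant-2\psi_1$. If $\psi_1=0$, then $\delta_1\leqslant\delta_0\leqslant0$.

Therefore $\hat Z_{\psi,t}\subset M_\delta$ by (A.3.2). Subtracting the elements (A.3.1) and using induction on $r$ gives equality.

*Step 4: the remaining case.* Let $\epsilon=2$, $m\geqslant1$ and $\delta_1>\delta_0$. Consider the automorphism
$$\phi:y^\lambda\mapsto\big(s(\nu_1)/\nu_1\big)^{\alpha(\lambda)}y^\lambda .$$
It commutes with $s$. Before specialization, $\nu_1$ is a unit at the prime $(z)$ and $s(\nu_1)\equiv\nu_1$ modulo $z$. So $\phi$ preserves the order along $(z,y-1)$. The ring $\mathcal A$ is the part of $\mathcal O[z^{-1}][Y]$ where this order is nonnegative. Comparing exponents, we get
$$\big(\nu_1s(\nu_1)\big)^{\psi_1}\phi(\hat Z_\psi)=\hat Z'_{\psi'},\qquad\psi'=(-\psi_1,\psi_2,\dots,\psi_m).$$
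Here $\hat Z'$ is defined like $\hat Z$, with $\nu_1$ and $s(\nu_1)$ exchanged. Steps 1 to 3 apply to it without change.

After specialization, $s(\nu_1)/\nu_1$ is a unit congruent to $-1$ modulo $z$. So $\phi$ preserves the $v^j$ and exchanges $v_+$ and $v_-$. By step 3 we have $\phi(M_\delta)=z^o\hat Z'_{\psi',t}$ for some $\psi'$ and $o$. Hence $M_\delta=z^{o+2\psi_1}\hat Z_{\psi,t}$. ∎

## List of notations

- 1.1: $X$, $Y$, $V$, $W$, $\widetilde W$, $\Pi$, $\epsilon_\alpha$, $\beta_\alpha$, $C$, $\Omega$, $\|\cdot\|$
- 1.2: $H$, $F$, $F_l$, $J$, $R$, $P$, $\nu_f$, $d_a$, $d_w$, $\mathbf D$, $\mathbf N$, $\mathbf H$
- 1.3: $\nu(p',p)$, $B(p',p)$, $b_w$, $B_\psi$
- 2.1: $y^\lambda$, $\Gamma$, $\mathcal C$, $\operatorname{tr}$, $\mathcal O$, $I$, $\hat M$, $z$, $y$, $\mathcal A$
- 2.2, 2.3: $Z_\psi$, $\mathbf r_{\lambda,\psi}$, $\mathsf B$, $\mathsf Z$
- 3.1: $N$, $\mathrm{vol}$, $\operatorname{ld}$, $v_\mu$, $v_\pm$
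- 3.2, 3.3: $T_\chi$, $\mathfrak T_\chi$, $J_D$, $\mathcal V_D$
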